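\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Hm}{\dot H^{-1}}

\begin{document}

\title{Large Time Behavior of the Euler-Korteweg and Gross-Pitaevskii equations in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that small, localized, irrotational perturbations of a linearly stable constant state of the two dimensional Euler-Korteweg system exist globally and scatter, for an arbitrary capillarity coefficient. In particular, the constant solution of the planar Gross-Pitaevskii equation is asymptotically stable. The corresponding results were known in dimensions three and higher. The proof uses the space-time resonance method. The obstacles are the nonintegrable linear decay and a degenerate resonance at zero frequency.
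\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the Euler-Korteweg system for potential flows in the plane,
\begin{equation}\label{EK}
\begin{cases}
\partial_t\rho+\nabla\cdot(\rho\nabla\phi)=0,\\
\partial_t\phi+\frac12|\nabla\phi|^2+g(\rho)=K(\rho)\Delta\rho+\frac12K'(\rho)|\nabla\rho|^2,\\
(\rho,\phi)_{\vert t=0}=(\rho_0,\phi_0),
\end{cases}
\end{equation}
where $\rho:\RR^+\times\RR^2\to(0,\infty)$ is the density and $\nabla\phi$ is the velocity. The enthalpy $g$ and the capillarity $K>0$ are smooth on $(0,\infty)$. We work near a constant density $\rho_c$ with $g(\rho_c)=0$ and $g'(\rho_c)>0$.

The system describes compressible fluids with internal capillarity, and it contains the equations of superfluids. When $K=1/\rho$ and $g=2(\rho-1)$, the function $\psi=\sqrt\rho\,e^{i\phi/2}$ solves the Gross-Pitaevskii equation
\begin{equation}\label{GP}
i\partial_t\psi+\Delta\psi=(|\psi|^2-1)\psi .
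\end{equation}

Gustafson, Nakanishi and Tsai proved that small perturbations of $\psi=1$ scatter in dimensions $d\ge4$ \cite{GNT06}, and in dimension three for localized data \cite{GNT09}. Guo, Hani and Nakanishi \cite{GHN} replaced the localization by angular regularity. In dimension two, dispersive solutions were constructed in \cite{GNT07} from data prescribed at $t=\infty$. For \eqref{EK}, which is quasilinear, the local theory is due to Benzoni-Gavage, Danchin and Descombes \cite{BDD}. Audiard and Haspot \cite{AH} obtained global existence and scattering for small irrotational data when $d\ge3$. To our knowledge, the large time behavior for the planar Cauchy problem has remained open for \eqref{GP}, and so has global existence of small smooth solutions of \eqref{EK} for general $K$.

Two features make the plane special. Linear waves decay like $t^{-1}$, so a quadratic nonlinearity is not integrable in time; see \cite{Liu} for recent almost global results on quadratic Schr\"odinger equations. Moreover, there are traveling waves of arbitrarily small energy \cite{BGS,Aud}, so smallness of the energy cannot imply scattering.

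Our scheme is adapted from the work of You \cite{You} on the three dimensional Klein-Gordon-Schr\"odinger system. There, the stronger decay estimate is required only away from the frequencies produced by resonances, and the weighted norm of the profile is allowed to grow. Fractional moments are then recovered on each dyadic time interval, by interpolating this growth with the decay of the $L^2$ increment of the profile. We follow this plan, with the origin as the exceptional frequency. In two dimensions it has to be supplemented by angular regularity.

\subsection{Main result}

\begin{theorem}\label{thm:main}
For every $\kappa\in(0,1/10)$ there are $N\in\mathbb N$ and $\epsilon_*>0$ with the following property. Let $\rho_0-\rho_c$ and $\phi_0$ be real Schwartz functions on $\RR^2$ such that
\begin{equation}\label{data}
\epsilon_0:=\|(\rho_0-\rho_c,\phi_0)\|_{H^N}+\|\jb x^2(\rho_0-\rho_c,\phi_0)\|_{H^6}\le\epsilon_*.
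\end{equation}
Then \eqref{EK} has a unique global smooth solution, and for $t\ge0$
\begin{align*}
\|(\rho-\rho_c,\nabla\phi)(t)\|_{W^{6,p}}&\lesssim\epsilon_0\jb t^{-1+2/p},\qquad 2\le p\le6,\\
\|(\rho-\rho_c,\nabla\phi)(t)\|_{W^{6,\infty}}&\lesssim\epsilon_0\jb t^{-1+\kappa}.
\end{align*}
Moreover, there is a solution $(n_\infty,\phi_\infty)$ of the linear system
\[
\partial_tn_\infty+\rho_c\Delta\phi_\infty=0,\qquad \partial_t\phi_\infty+g'(\rho_c)n_\infty=K(\rho_c)\Delta n_\infty
\]
such that
\[
\|(\rho-\rho_c-n_\infty)(t)\|_{H^{10}}+\|\nabla(\phi-\phi_\infty)(t)\|_{H^9}\lesssim\epsilon_0\jb t^{-2/3+\kappa}.
\]
\end{theorem}

No symmetry and no vanishing moments are required of the data. For the Gross-Pitaevskii equation we deduce the following.

\begin{theorem}\label{thm:GP}
Let $\kappa$ and $N$ be as above. Let $\psi_0-1$ be a Schwartz function on $\RR^2$, and suppose that $\epsilon:=\|\psi_0-1\|_{H^N}+\|\jb x^2(\psi_0-1)\|_{H^6}$ is small enough. Then the solution of \eqref{GP} with data $\psi_0$ never vanishes, and
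\[
\|\psi(t)-1\|_{L^\infty}\lesssim\epsilon\jb t^{-2/3+\kappa},\qquad
\big\||\psi(t)|^2-1\big\|_{L^\infty}+\|\nabla\psi(t)\|_{L^\infty}\lesssim\epsilon\jb t^{-1+\kappa}.
\]
The pair $(|\psi|^2,2\arg\psi)$ scatters as in Theorem \ref{thm:main}.
\end{theorem}

Two further ingredients enter the proof. The first is a polynomial identity, Lemma \ref{lem:identity}. It splits each quadratic interaction into a part removable by a normal form and a multiple of the null symbol $\xi_1\wedge\xi_2$. Splittings of this kind go back to \cite{Kos,OTT} for Klein-Gordon equations; see also \cite{PS}. The second is an estimate for the linearized flow in $\Hm$, the symplectic dual of the energy space. It controls the weighted norm without loss of derivatives or loss at low frequencies. The use of the rotation field in two dimensional resonance analysis follows \cite{GMScap,DIP}. Estimating a scaling field through the linearized equation is an idea found, for example, in \cite{HIT}.

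\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the analysis of the phase and the linear and bilinear estimates. The bootstrap argument is set up in Section \ref{sec:scheme}. Sections \ref{sec:energy}, \ref{sec:loc} and \ref{sec:decay} give the energy, localization and decay estimates, and complete the proof of Theorem \ref{thm:main}. Theorem \ref{thm:GP} is derived in Section \ref{sec:GP}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Setup}
After rescaling $t,x,\rho,\phi$ we have $\rho_c=1$ and $K(1)=g'(1)=1$. Put $n=\rho-1$ and
\[
H(\xi)=|\xi|\jb\xi,\qquad U(\xi)=\frac{|\xi|}{\jb\xi},\qquad v=n+iU\phi,\qquad f=e^{itH}v .
\]
We identify symbols with Fourier multipliers, and radial symbols with functions of $|\xi|$. Then \eqref{EK} becomes
\begin{equation}\label{eq:v}
(\partial_t+iH)v=\cN(v):=\bD\cF(\bA v),
\end{equation}
where $\bA v=(n,\nabla n,\Delta n,\nabla\phi)$, $\bD(F_1,F_2)=-\nabla\cdot F_1+iUF_2$, and
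\[
\cF=\Big(n\nabla\phi,\ -\tfrac12|\nabla\phi|^2+n-g(\rho)+(K(\rho)-1)\Delta n+\tfrac12K'(\rho)|\nabla n|^2\Big).
\]
The function $\cF$ is smooth near $0$ and vanishes there to second order. The operator $\bA$ acts on $v$ and $\bar v$ by multipliers, and
\[
|\partial^\alpha\bA(\xi)|\lesssim\jb\xi^2|\xi|^{-|\alpha|},\qquad |\partial^\alpha\bD(\xi)|\lesssim|\xi|^{1-|\alpha|}.
\]
In particular, $\bD$ maps $L^2$ to $\Hm$. We write $\cN=\cN_2+\cN_3$, where $\cN_2$ is the quadratic part.

The linearization along the solution is the real-linear operator
\[
\bL\dot v=(\partial_t+iH)\dot v-\cN'(v)\dot v .
\]
Let $\Omega=x_1\partial_2-x_2\partial_1$. By rotation invariance,
\begin{equation}\label{eq:rot}
\bL\Omega v=0,\qquad \bL\Omega^2v=\cN''(v)(\Omega v,\Omega v).
\end{equation}
We also use
\[
\cL=x\cdot\nabla+2-itG,\qquad G(\xi)=\xi\cdot\nabla H(\xi)=H+HU^2 .
\]
Since $\widehat{\cL v}=-e^{-itH}\xi\cdot\nabla_\xi\widehat f$, the operator $\cL$ commutes with $\partial_t+iH$, and
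\begin{equation}\label{eq:xf}
\|xf\|_2\lesssim\|\cL v\|_{\Hm}+\|\Omega v\|_{\Hm}.
\end{equation}

\subsection{Space-time resonances}
Write $v^+=v$, $v^-=\bar v$ and $\xi=\xi_1+\xi_2$. The interaction of $v^{\iota_1}$ and $v^{\iota_2}$ has the phase
\[
\Phi=\Phi_{\iota_1\iota_2}=H(\xi)-\iota_1H(\xi_1)-\iota_2H(\xi_2).
\]
In the terminology of \cite{GMS,GNT09}, time resonances are the zeros of $\Phi$, and space resonances are the critical points of $\Phi$ at fixed $\xi$. The latter satisfy $\xi_1\wedge\xi_2=0$. The next identity shows that both can occur together only if one of the three frequencies vanishes.

\begin{lemma}\label{lem:identity}
With $e=|\xi|^2+|\xi_1|^2+|\xi_2|^2$, we have
\begin{equation}\label{eq:identity}
\Pi:=\prod_{\iota_1,\iota_2}\Phi_{\iota_1\iota_2}=4|\xi|^2|\xi_1|^2|\xi_2|^2(3+2e)-4(1+e)^2(\xi_1\wedge\xi_2)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal H(\alpha,\beta,\gamma)=2(\alpha\beta+\beta\gamma+\gamma\alpha)-\alpha^2-\beta^2-\gamma^2$ and $(\alpha,\beta,\gamma)=(|\xi|^2,|\xi_1|^2,|\xi_2|^2)$. Heron's formula gives $\mathcal H:=\mathcal H(\alpha,\beta,\gamma)=4(\xi_1\wedge\xi_2)^2$. Multiplying out the four phases gives $-\Pi=\mathcal H(\alpha+\alpha^2,\beta+\beta^2,\gamma+\gamma^2)$. The homogeneous parts of this polynomial, of degrees $2,3,4$, are
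\[
\mathcal H,\qquad 2e\mathcal H-12\alpha\beta\gamma,\qquad e^2\mathcal H-8e\alpha\beta\gamma .
\]
Their sum is $(1+e)^2\mathcal H-4\alpha\beta\gamma(3+2e)$.
\end{proof}

\subsection{Littlewood-Paley projections and parameters}
The letters $\lambda,\mu$ denote numbers in $2^{\mathbb Z}$, and $S,T$ denote dyadic numbers $\ge1$. Let $1=\sum_\lambda P_\lambda$ be a smooth radial partition of unity, with $P_\lambda$ supported in $\lambda/2\le|\xi|\le2\lambda$, and write $u_\lambda=P_\lambda u$. In upper bounds we do not distinguish $P_\lambda$ from $P_{\lambda/2}+P_\lambda+P_{2\lambda}$.

We fix a small $\delta\in(0,10^{-3})$ depending on $\kappa$, then an odd integer $N\ge10/\delta$, and finally $\epsilon_*$. Implicit constants may depend on $\delta,N,g,K$. On a time interval $[T,2T]$, the notation
\[
A\lessapprox B\qquad\text{means}\qquad A\lesssim T^{C\delta}B .
\]
Here, and whenever it multiplies $\delta$ in an exponent, $C$ is an absolute constant. We set $r=1/\delta$.

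\subsection{Linear estimates}
Fix a smooth function $\chi$ supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$.

\begin{lemma}\label{lem:kernel}
For $t>0$, $|s|\le t/4$, and $k\in\mathbb Z$ with $k^2\le\lambda t$,
\[
\sup_x\Big|\int e^{i(x\cdot\xi-tH(\xi)+s|\xi|+k\arg\xi)}\chi(|\xi|/\lambda)\,d\xi\Big|\lesssim\min\big(t^{-1},\lambda^{3/2}t^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
If $t\lambda\jb\lambda\le1$, the trivial bound $\lambda^2$ suffices. Otherwise use polar coordinates with $\varrho=|\xi|$, noting that $H'(\varrho)\ge\jb\varrho$ and $H''(\varrho)\approx\varrho/\jb\varrho$.

If $|x|\le t\jb\lambda/16$, the $\varrho$-derivative of the phase is monotone and has modulus at least $tH'/2$. The first derivative test bounds the integral by $\lambda/(t\jb\lambda)$, which is enough.

If $|x|>t\jb\lambda/16$, the angular integral produces the Bessel function $J_k(z)$ at $z=\varrho|x|\gtrsim1+k^2$. The function $u=z^{1/2}J_k$ solves $u''+u=(k^2-\frac14)z^{-2}u$. Variation of constants gives $u=\sum_\pm e^{\pm iz}\alpha_\pm(z)$, with
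\[
|\alpha_\pm'|\lesssim(1+k^2)z^{-2}(|\alpha_+|+|\alpha_-|),\qquad|\alpha_\pm(\infty)|=(2\pi)^{-1/2}.
\]
By Gronwall's inequality, $\alpha_\pm$ are bounded and of bounded variation on this range of $z$, uniformly in $k$. The second derivative test in $\varrho$ bounds the integral by
\[
\lambda\,(t\lambda\jb\lambda)^{-1/2}\min\big((t\lambda/\jb\lambda)^{-1/2},\lambda\big),
\]
as required.
\end{proof}

The case $s=k=0$ recovers the dispersive estimate of \cite{GNT06}. For $2<p<\infty$ it gives
\begin{equation}\label{eq:disp}
\|e^{-itH}P_\lambda h\|_p\lesssim t^{-1+2/p}\|h\|_{p'},\qquad\|h\|_{p'}\lesssim\|h\|_2^{2/p}\|xh\|_2^{1-2/p},
\end{equation}
where the second inequality follows by applying H\"older's inequality inside and outside a ball. By the $TT^*$ argument, $e^{-itH}$ maps $L^2$ to $L^q_tL^p_x$ when $1/q+1/p=1/2$ and $2\le p<\infty$. Taking $p=r$ and using Bernstein's inequality,
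\begin{equation}\label{eq:str}
\int_T^{2T}\|e^{-itH}h\|_\infty\,dt\lessapprox T^{1/2}\|h\|_2\qquad\text{if $h$ has frequencies $\lesssim T^\delta$.}
\end{equation}
The decay rate $t^{-1}$ without loss will come from the next lemma.

\begin{lemma}\label{lem:split}
Let $\widehat h$ be supported in $\lambda/2\le|\xi|\le2\lambda$, and put
\[
\alpha=\lambda^{-1}\|h\|_2,\qquad\beta=\|xh\|_2,\qquad\gamma=\alpha+\lambda^{-1}\|\Omega^2h\|_2 .
\]
For each $T$ we can write $h=h'+h''$, where both terms have frequencies $\approx\lambda$, and
\[
\|e^{-itH}h'\|_\infty\lesssim t^{-1}\alpha^{1/4}\beta^{1/2}\gamma^{1/4}\quad(t\ge T),\qquad
\|h''\|_2\lesssim\frac\beta T+\min\Big(\|h\|_2,\frac\gamma T\Big).
\]
\end{lemma}

\begin{proof}
Assume $h\ne0$, and expand $\widehat h(\varrho,\theta)=\sum_k\int e^{ik\theta+is\varrho}c_k(s)\,ds$. By Plancherel's theorem, the $\ell^2_kL^2_s$ norms satisfy
\[
\|c\|\lesssim\lambda^{1/2}\alpha,\qquad\|sc\|\lesssim\lambda^{-1/2}\beta,\qquad\|k^2c\|\lesssim\lambda^{1/2}\gamma .
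\]
Let $\widehat{h'}$ be $\chi(\varrho/\lambda)$ times the part of the expansion with $|s|\le T/4$ and $k^2\le\lambda T$. The bound for $h''=h-h'$ follows from these three inequalities.

For $\omega=\alpha^{-1}+\lambda|s|/\beta+k^2/\gamma$ we have $\|\omega c\|\lesssim\lambda^{1/2}$ and
\[
\sum_k\int\omega^{-2}ds=\frac{2\beta}\lambda\sum_k\frac1{\alpha^{-1}+k^2/\gamma}\lesssim\frac\beta\lambda(\alpha\gamma)^{1/2}.
\]
Hence $\sum_k\int|c_k|\,ds\lesssim\alpha^{1/4}\beta^{1/2}\gamma^{1/4}$, and Lemma \ref{lem:kernel} gives the bound for $h'$.
\end{proof}

\subsection{Bilinear estimates}
Define
\[
\widehat{T_\sigma(u_1,u_2)}(\xi)=(2\pi)^{-2}\int\sigma(\xi,\xi_1)\widehat u_1(\xi_1)\widehat u_2(\xi_2)\,d\xi_1,\qquad\xi_2=\xi-\xi_1 .
\]
Fix $\lambda\le\mu$, and consider the region $\lambda/2\le|\xi_1|\le2\lambda$, $\mu/2\le|\xi_2|\le2\mu$. We write $\sigma\in S[A]$ if, on this region,
\[
|\partial_\xi^\alpha\partial_{\xi_1}^\beta\sigma|\lesssim A|\xi|^{-|\alpha|}\lambda^{-|\beta|}\qquad\text{for all }\alpha,\beta .
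\]
The size $A$ may depend on $|\xi|$, and $S[A]\cdot S[A']\subset S[AA']$. After a dyadic decomposition of both inputs, with the lower frequency placed first,
\begin{equation}\label{eq:N2}
\cN_2(v)=\sum T_m(v^{\iota_1},v^{\iota_2}),\qquad m\in S[\,|\xi|\jb\mu^2].
\end{equation}
The sum runs over the signs and over $\lambda\le\mu$, and each $m$ is supported in the corresponding region. Sums of bilinear terms below have the same range unless stated otherwise. We abbreviate $T_\sigma(v^{\iota_1},v^{\iota_2})$ to $T_\sigma$. By \eqref{eq:v},
\begin{equation}\label{eq:nf}
(\partial_t+iH)T_\sigma=iT_{\sigma\Phi}+T^\sharp_\sigma,\qquad T^\sharp_\sigma:=T_\sigma(\cN^{\iota_1},v^{\iota_2})+T_\sigma(v^{\iota_1},\cN^{\iota_2}).
\end{equation}

\begin{lemma}\label{lem:bilinear}
Let $\sigma\in S[A]$ be supported in the above region, with $A$ constant. For $1/p_1+1/p_2=1/p$ and $1<p<\infty$,
\begin{equation}\label{eq:CM}
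\|T_\sigma(u_1,u_2)\|_p\lesssim A\|P_\lambda u_1\|_{p_1}\|P_\mu u_2\|_{p_2}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:null}
t\,\|T_{\sigma\,\xi_1\wedge\xi_2}\|_2\lesssim A\Big(\mu\|v_\mu\|_\infty\big(\|v_\lambda\|_2+\lambda\|xf\|_2\big)+\lambda\|v_\lambda\|_\infty\|\Omega v_\mu\|_2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\sigma=\int c(y,\xi)e^{iy\cdot\xi_1}dy$. Then $c(y,\cdot)$ is a Mikhlin multiplier of norm $\lesssim A\lambda^2\jb{\lambda y}^{-3}$, and
\[
T_\sigma(u_1,u_2)=\int c(y,-i\nabla)\big[u_1(\cdot+y)u_2\big]dy.
\]
This proves \eqref{eq:CM}.

For \eqref{eq:null}, express the integral in terms of $f$, so that it contains the factor $e^{it\Phi}$. At fixed $\xi$, the field $Z=\xi_2^\perp\cdot\nabla_{\xi_1}$ is divergence free, and
\[
Z\Phi=\iota_1\frac{H'(|\xi_1|)}{|\xi_1|}\,\xi_1\wedge\xi_2 .
\]
Thus $t\sigma(\xi_1\wedge\xi_2)e^{it\Phi}=\tilde\sigma Ze^{it\Phi}$ with $\tilde\sigma\in S[A\lambda]$. Integrate by parts. We have $Z\tilde\sigma\in S[A\mu]$. On the first profile $Z$ produces $\xi_2^\perp\cdot\nabla\widehat{f^{\iota_1}}$, and on the second it produces $-\Omega\widehat{f^{\iota_2}}$. Applying \eqref{eq:CM} gives the three terms of \eqref{eq:null}.
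\end{proof}

Define $\Psi$ in the same way as $\Phi$, with $H$ replaced by $HU^2=|\xi|^3/\jb\xi$. Then
\[
G(\xi)-\iota_1G(\xi_1)-\iota_2G(\xi_2)=\Phi+\Psi .
\]

\begin{lemma}\label{lem:division}
For every $m$ in \eqref{eq:N2} there are symbols $m_1,\dots,m_4$, supported in the same region, such that
\[
m=m_1\Phi+m_2\,\xi_1\wedge\xi_2,\qquad m(\Phi+\Psi)=m_3\Phi+m_4\,\xi_1\wedge\xi_2,
\]
and
\[
m_1\in S\Big[\frac{\jb\mu^3}{\lambda\mu}\Big],\quad m_2\in S\Big[\frac{\jb\mu^4}{\lambda\mu^2}\Big],\quad m_3\in S[\,|\xi|\jb\mu^2],\quad m_4\in S\Big[\frac{|\xi|\jb\mu^3}\mu\Big].
\]
\end{lemma}

\begin{proof}
Put $\nu=\lambda|\xi|/\mu$, which is comparable to the smallest of the three frequencies. We construct $p,q$ such that $1=p\Phi+q\,\xi_1\wedge\xi_2$ and
\begin{equation}\label{eq:pq}
p\in S\Big[\frac{\jb\mu}{\nu\mu^2}\Big],\qquad q\in S\Big[\frac{\jb\mu^2}{\nu\mu^3}\Big],\qquad\Psi p\in S[1],\qquad\Psi q\in S\Big[\frac{\jb\mu}\mu\Big].
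\end{equation}
The lemma then holds with $m_1=mp$, $m_2=mq$, $m_3=m(1+\Psi p)$ and $m_4=m\Psi q$.

There are three regimes:
\begin{itemize}
\item[(i)] $\lambda\le2^{-5}\mu$;
\item[(ii)] $\lambda>2^{-5}\mu$ and $|\xi|\le2^{-9}\mu$;
\item[(iii)] $\lambda>2^{-5}\mu$ and $|\xi|\ge2^{-10}\mu$.
\end{itemize}
The last two are glued by a smooth cutoff in $\xi/\mu$, which belongs to $S[1]$.

Suppose first that we are in (i) with $\iota_2=-$, or in (ii) with $\iota_1=\iota_2$. The two large terms of $\Phi$ then have the same sign, so $|\Phi|\approx\mu\jb\mu$. Since $\Psi\in S[\mu^3/\jb\mu]$, we may take $p=1/\Phi$ and $q=0$.

In the other cases, either the two large terms have opposite signs or $\nu\approx\mu$. The mean value theorem gives $\Psi\in S[\nu\mu^2/\jb\mu]$. For the same reason, one of the three factors of $\Pi/\Phi$ lies in $S[\nu\jb\mu]$, while the other two lie in $S[\mu\jb\mu]$. Let $\Pi_0=4|\xi|^2|\xi_1|^2|\xi_2|^2(3+2e)$. By \eqref{eq:identity} we may take
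\[
p=\frac{\Pi/\Phi}{\Pi_0},\qquad q=\frac{4(1+e)^2\,\xi_1\wedge\xi_2}{\Pi_0}.
\]
We have $\Pi_0^{-1}\in S[\nu^{-2}\mu^{-4}\jb\mu^{-2}]$ and $\xi_1\wedge\xi_2=\xi_1\wedge\xi\in S[\nu\mu]$. Hence \eqref{eq:pq} holds.
\end{proof}

\section{Nonlinear iterative scheme}\label{sec:scheme}

\subsection{Local solutions}
We use the following result of \cite{BDD}. If $s>2$, $(\rho_0-1,\nabla\phi_0)\in H^{s+1}\times H^s$ and $\rho_0>0$, then there is a unique local solution that is continuous in time with values in this space. It can be continued as long as $\rho$ stays in a compact subset of $(0,\infty)$ and $(\rho,\nabla\phi)$ stays bounded in $W^{2,\infty}\times W^{1,\infty}$. We recover $\phi$ by integrating the second equation of \eqref{EK} in time. For Schwartz data, $(n,\phi)$ thus belongs to every $H^s$.

As in \cite{BDD}, set
\[
\ell=\int_1^\rho\sqrt{K(s)/s}\,ds,\qquad a=\sqrt{\rho K(\rho)},\qquad w=\ell+i\phi .
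\]
With $a$ and $g$ regarded as functions of $\ell$, the system reads
\begin{equation}\label{eq:w}
\partial_tw=ia\Delta w+\tfrac i2\nabla w\cdot\nabla w-ig .
\end{equation}
The solution remains in the Schwartz class. Indeed, with $\omega=\jb x/\jb{x/R}$, equation \eqref{eq:w} gives, on compact time intervals,
\[
\frac d{dt}\|\omega^kw\|_2\lesssim\|\omega^kw\|_2+\|\omega^{k-1}\nabla w\|_2+\|\omega^k|\nabla w|^2\|_2\lesssim1+\|\omega^kw\|_2
\]
uniformly in $R\ge1$. The last step is interpolation with unweighted Sobolev norms. Letting $R\to\infty$ proves the claim, which justifies all computations below.

\subsection{The bootstrap assumption}
Define
\[
\|v\|_{X_p}=\sum_\lambda\jb\lambda^8\|v_\lambda\|_p,\qquad\|v\|_Y=\sum_\lambda\lambda^{1/2}\jb\lambda^8\|v_\lambda\|_\infty .
\]
The factor $\lambda^{1/2}$ makes $Y$ weak at the resonant frequency $0$. For a solution on $[0,t_*]$, let
\[
I_0=[0,1]\cap[0,t_*],\qquad I_T=[T,2T]\cap[0,t_*],
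\]
and set
\[
\|v\|_{Z}=\sup_{t\le t_*}\Big\{\jb t^{1/2}\|v\|_{X_4}+\jb t^{2/3}\|v\|_{X_6}\Big\}+\sup_{I\in\{I_0,I_1,I_2,I_4,\dots\}}\int_I\|v\|_Y\,dt .
\]
Throughout Sections \ref{sec:energy}--\ref{sec:decay} we assume
\begin{equation}\label{boot}
\|v\|_Z\le\epsilon_1:=\epsilon_0^{2/3},
\end{equation}
and we prove, with a constant independent of $t_*$, that
\begin{equation}\label{improved}
\|v\|_Z\lesssim\epsilon_0 .
\end{equation}
The norm $Z$ depends continuously on $t_*$, and it is $\lesssim\epsilon_0$ at $t_*=0$. It also controls the quantities in the continuation criterion. Hence, for small $\epsilon_*$, the solution is global and satisfies \eqref{improved} for all times.

\subsection{Implications of the bootstrap assumption}
Let $y=(\ell,\nabla\ell,\nabla\phi)$. Bernstein's inequality and \eqref{boot} give
\[
\|\bA v\|_{W^{6,p}}\lesssim\|v\|_{X_p},\qquad\|y\|_{W^{6,\infty}}+\|\bA v\|_{W^{5,\infty}}\lesssim\epsilon_1 .
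\]
By \eqref{EK}, each term of $\partial_t\rho$ and $\partial_t\nabla\phi$ contains a derivative of $y$. Therefore
\begin{equation}\label{eq:Y}
\|\nabla y\|_{W^{5,\infty}}+\|\partial_t(\rho,\nabla\rho,\nabla\phi)\|_\infty\lesssim\|v\|_Y .
\end{equation}
Finally, for any fixed $C_0$ and small enough $\epsilon_*$,
\begin{equation}\label{eq:gronwall}
\exp\Big(C_0\int_0^t\|v\|_Y\,ds\Big)\lesssim\jb t^{\delta/3}.
\end{equation}

\section{Energy estimates}\label{sec:energy}

\subsection{The linearized equation}

\begin{lemma}\label{lem:lin}
Assume \eqref{boot}. For $X=H^1$ or $X=\Hm$, and $\dot v\in C^1([0,t_*];H^1\cap\Hm)$,
\[
\|\dot v(t)\|_X\lesssim\|\dot v(0)\|_X+\int_0^t\big(\|v\|_Y\|\dot v\|_X+\|\bL\dot v\|_X\big)ds .
\]
\end{lemma}

\begin{proof}
The system \eqref{EK} has the form $\partial_t(\rho,\phi)=JE'(\rho,\phi)$, where $J(z_1,z_2)=(z_2,-z_1)$ and
\[
E=\int\Big(\tfrac12\rho|\nabla\phi|^2+\tfrac12K(\rho)|\nabla\rho|^2+\int_1^\rho g\Big)dx .
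\]
Write $\dot v=\dot n+iU\dot\phi$, $z=(\dot n,\dot\phi)$, and $\bL\dot v=F_1+iUF_2$. Then $\partial_tz=JE''z+F$, and
\[
\langle E''z,z\rangle=\int\rho|\nabla\dot\phi|^2+2\dot n\nabla\phi\cdot\nabla\dot\phi+K|\nabla\dot n|^2+2K'\dot n\nabla\rho\cdot\nabla\dot n+\big(g'+\tfrac12K''|\nabla\rho|^2\big)\dot n^2 .
\]
Let $\mathcal E=H^1\times\dot H^1$, so that $\|z\|_{\mathcal E}=\|\dot v\|_{H^1}$. By smallness and \eqref{eq:Y},
\[
\langle E''z,z\rangle\approx\|z\|_{\mathcal E}^2,\qquad|\langle(\partial_tE'')z,z\rangle|\lesssim\|v\|_Y\|z\|_{\mathcal E}^2 .
\]
Since $J$ is skew-symmetric,
\[
\frac d{dt}\langle E''z,z\rangle=\langle(\partial_tE'')z,z\rangle+2\langle E''z,F\rangle .
\]
This proves the case $X=H^1$.

For the other case, set $\zeta=J^{-1}z=(-\dot\phi,\dot n)$. As $U/|\xi|=\jb\xi^{-1}$, we have
\[
\|\zeta\|_{\mathcal E'}=\|\dot v\|_{\Hm},\qquad\|J^{-1}F\|_{\mathcal E'}=\|\bL\dot v\|_{\Hm}.
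\]
By the Lax-Milgram theorem, $\eta=(E'')^{-1}\zeta\in\mathcal E$ is well defined, and $\langle\zeta,\eta\rangle\approx\|\eta\|_{\mathcal E}^2\approx\|\zeta\|_{\mathcal E'}^2$. We have $\partial_t\zeta=E''z+J^{-1}F$ and $\langle E''z,\eta\rangle=\langle\zeta,z\rangle=0$. Consequently,
\[
\frac d{dt}\langle\zeta,\eta\rangle=2\langle J^{-1}F,\eta\rangle-\langle(\partial_tE'')\eta,\eta\rangle ,
\]
and the case $X=\Hm$ follows.
\end{proof}

\subsection{Higher Sobolev norms}

\begin{proposition}\label{prop:energy}
Assume \eqref{boot}. For $0\le t\le t_*$,
\[
\|v(t)\|_{H^N}+\|\Omega v(t)\|_{\Hm\cap H^5}\lesssim\epsilon_0\jb t^{\delta/3}.
\]
\end{proposition}

\begin{proof}
Conservation of $E$ gives $\|v\|_{H^1}\approx\|y\|_2\lesssim\epsilon_0$. Since $\Omega u=\nabla\cdot(x^\perp u)$, assumption \eqref{data} controls $\Omega v(0)$ in $\Hm\cap H^5$. The bound for $\Omega v$ in $\Hm\cap H^1$ now follows from \eqref{eq:rot}, Lemma \ref{lem:lin} and \eqref{eq:gronwall}.

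For higher derivatives we commute \eqref{eq:w} with $\cA=a\Delta$. The linearization of \eqref{eq:w} is
\[
\bM\dot w=\partial_t\dot w-i\cA\dot w-i\nabla w\cdot\nabla\dot w-ih\operatorname{Re}\dot w,\qquad h=a_\ell\Delta w-g_\ell .
\]
It is conjugate to $\bL$ through $\dot w=\sqrt{K/\rho}\,\dot n+i\dot\phi$. Thus Lemma \ref{lem:lin} holds for $\bM$ in the norm
\[
\|\dot w\|_{\mathcal E}=\|\operatorname{Re}\dot w\|_{H^1}+\|\nabla\operatorname{Im}\dot w\|_2 .
\]

Say that an expression has type $(k,M)$ if it is a finite sum of terms $c(y)\partial^{\alpha_1}y\cdots\partial^{\alpha_s}y$, where $c$ is smooth, $s\ge k$, all $|\alpha_i|\ge1$, and $\sum|\alpha_i|\le M$. For example, $\partial_ta$ has type $(1,1)$, and $\cA^jw$ has type $(1,2j-1)$. Direct computation gives
\begin{align*}
[\bM,\cA]\dot w&=(\partial_ta-i\nabla w\cdot\nabla a)\Delta\dot w+ia\big(2\nabla^2w:\nabla^2\dot w+\nabla\Delta w\cdot\nabla\dot w\big)\\
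&\quad+ia\big(2\nabla h\cdot\nabla+\Delta h\big)\operatorname{Re}\dot w,\\
\bM\cA w&=(\partial_ta-i\nabla w\cdot\nabla a)\Delta w+ia\big(\nabla^2w:\nabla^2w-g_{\ell\ell}|\nabla\ell|^2-a_\ell\Delta w\Delta\ell\big).
\end{align*}
In the commutator, the coefficient of a derivative of order $k\le2$ has type $(1,3-k)$. The expression $\bM\cA w$ has type $(2,2)$. By induction, $\bM\cA^jw$ has type $(2,2j)$. Also, $\cA^jw-a^j\Delta^jw$ has type $(2,2j-1)$.

By the Gagliardo-Nirenberg inequality, an expression of type $(2,M)$ has $L^2$ norm $\lesssim\|\nabla y\|_\infty\|\nabla y\|_{H^{M-2}}$. With $N=2j+1$, we obtain
\[
\|v\|_{H^N}\approx\|y\|_{H^{2j}}\approx\|y\|_2+\|\cA^jw\|_{\mathcal E},\qquad\|\bM\cA^jw\|_{H^1}\lesssim\|v\|_Y\|v\|_{H^N}.
\]
Next, $\bM\Omega w=0$. The commutator formula and \eqref{eq:Y} therefore give
\[
\|\Omega v\|_{H^5}\approx\|\Omega w\|_{\mathcal E}+\|\cA^2\Omega w\|_{\mathcal E},\qquad\|\bM\cA^2\Omega w\|_{H^1}\lesssim\|v\|_Y\|\Omega v\|_{H^5}.
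\]
We conclude by applying Lemma \ref{lem:lin} and \eqref{eq:gronwall} to $\cA^jw$ and $\cA^2\Omega w$.
\end{proof}

\section{Localization estimates}\label{sec:loc}

\subsection{The weighted norm}

\begin{proposition}\label{prop:weight}
Assume \eqref{boot}. For $0\le t\le t_*$, we have $\|\jb xf(t)\|_2\lesssim\epsilon_0\jb t^\delta$.
\end{proposition}

\begin{proof}
Since $\cL$ commutes with $\partial_t+iH$,
\[
\bL\cL v=\cL\cN(v)-\cN'(v)\cL v=R_1-tR_2-it\sum T_{m(\Phi+\Psi)},
\]
where
\begin{align*}
R_1&=\big([x\cdot\nabla,\bD]+2\bD\big)\cF(\bA v)+\bD\big\{\cF'(\bA v)\big([x\cdot\nabla,\bA]-2\bA\big)v\big\},\\
R_2&=iG\cN_3(v)-\cN_3'(v)(iGv).
\end{align*}
Put $Q=\sum T_{m_3}$ and $V=\cL v+tQ$. By \eqref{eq:nf} and Lemma \ref{lem:division},
\begin{equation}\label{eq:V}
\bL V=R_1+Q+t\Big(\sum T^\sharp_{m_3}-R_2-\cN'(v)Q\Big)-it\sum T_{m_4\,\xi_1\wedge\xi_2}.
\end{equation}
We estimate the right side in $\Hm$.

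\emph{Quadratic terms.} The commutators in $R_1$ are multipliers with the same symbol bounds as $\bD$ and $\bA$. Together with \eqref{eq:CM} for $m_3/|\xi|$, this gives
\begin{equation}\label{eq:Q}
\|R_1\|_{\Hm}+\|Q\|_{\Hm}\lesssim\|v\|_{X_4}^2\lesssim\epsilon_1^2\jb t^{-1}.
\end{equation}

\emph{Cubic terms.} By H\"older's inequality and \eqref{eq:CM},
\[
\sum_\lambda\jb\lambda^2\|P_\lambda\cN\|_3\lesssim\|\cF(\bA v)\|_{W^{4,3}}\lesssim\|v\|_{X_6}^2,\qquad\|\bA Q\|_3\lesssim\|Q\|_{W^{2,3}}\lesssim\|v\|_{X_6}^2 .
\]
Since $G$ has order two, it follows that
\[
\Big\|\sum T^\sharp_{m_3}\Big\|_{\Hm}+\|R_2\|_{\Hm}+\|\cN'(v)Q\|_{\Hm}\lesssim\|v\|_{X_6}^3\lesssim\epsilon_1^3\jb t^{-2}.
\]

\emph{The null form.} Apply \eqref{eq:null} to $m_4/|\xi|\in S[\jb\mu^3/\mu]$. Bernstein's inequality gives $\|v_\lambda\|_2\lesssim\lambda^{1/2}\|f\|_{4/3}\lesssim\lambda^{1/2}\|\jb xf\|_2$. Hence the last term of \eqref{eq:V} is bounded by
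\begin{multline*}
\sum_{\lambda\le\mu}\jb\mu^3\Big((\lambda^{1/2}+\lambda)\|v_\mu\|_\infty\|\jb xf\|_2+\frac\lambda\mu\|v_\lambda\|_\infty\|\Omega v_\mu\|_2\Big)\\
\lesssim\|v\|_Y\big(\|\jb xf\|_2+\|\Omega v\|_{\Hm\cap H^3}\big).
\end{multline*}
For the second summand we used $\sum_{\lambda\le\mu}\lambda\|v_\lambda\|_\infty\le\min(\mu^{1/2},1)\|v\|_Y$.

By \eqref{eq:xf}, \eqref{eq:Q}, Proposition \ref{prop:energy} and $\epsilon_1^2\le\epsilon_0$,
\[
\|\jb xf\|_2\lesssim\|V\|_{\Hm}+\epsilon_0\jb t^{\delta/3}.
\]
Initially, $V(0)=\nabla\cdot(xv(0))$ has $\Hm$ norm $\lesssim\epsilon_0$. Lemma \ref{lem:lin} now yields
\[
\|V(t)\|_{\Hm}\lesssim\epsilon_0\log(2+t)+\int_0^t\|v\|_Y\big(\|V\|_{\Hm}+\epsilon_0\jb s^{\delta/3}\big)ds .
\]
By \eqref{eq:gronwall}, we get $\|V(t)\|_{\Hm}\lesssim\epsilon_0\jb t^{2\delta/3}\log(2+t)$, which suffices.
\end{proof}

\subsection{Decay with a small loss}
Let $t\in I_T$, and recall that $r=1/\delta$. By Proposition \ref{prop:weight}, $\|f\|_{r'}\lessapprox\epsilon_0$. Bernstein's inequality, Proposition \ref{prop:energy} and $N\delta\ge10$ give
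\begin{gather}
\|v_\lambda\|_2\lessapprox\epsilon_0\min(\lambda^{1-2\delta},\lambda^{-N}),\qquad\|\Omega v_\lambda\|_2\lessapprox\epsilon_0\lambda,\label{eq:L2}\\
\sum_{\lambda>T^\delta}\lambda^{20}\|v_\lambda\|_2\lesssim\epsilon_0T^{-5}.\label{eq:high}
\end{gather}
From \eqref{eq:disp}, \eqref{eq:high} and $\|v_\lambda\|_\infty\lesssim\lambda^{2\delta}\|v_\lambda\|_r$, we obtain
\begin{equation}\label{eq:Linf}
\sup_\lambda\|v_\lambda\|_r+\|v\|_{X_\infty}\lessapprox\epsilon_0T^{-1}.
\end{equation}
The operator $P_\lambda\bD$ has norm $\lesssim\lambda$ on every $L^p$. Hence
\begin{equation}\label{eq:N}
\|P_\lambda\cN\|_2\lessapprox\epsilon_0^2\lambda T^{-1},\qquad\|P_\lambda\cN\|_\infty\lessapprox\epsilon_0^2\lambda T^{-2},\qquad\|\cN_3\|_2\lessapprox\epsilon_0^3T^{-2}.
\end{equation}

\subsection{The second angular derivative}

\begin{proposition}\label{prop:Omega2}
Assume \eqref{boot}. For $t\in I_T$, we have $\|\Omega^2v(t)\|_{\Hm}\lessapprox\epsilon_0T^{1/2}$.
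\end{proposition}

\begin{proof}
On $I_T$, by \eqref{eq:rot}, \eqref{eq:Linf} and Proposition \ref{prop:energy},
\[
\|(\partial_t+iH)\Omega v\|_{H^2}\lesssim\|\bA v\|_{W^{3,\infty}}\|\Omega v\|_{H^5}\lessapprox\epsilon_0^2T^{-1}.
\]
The $L^4_{t,x}$ Strichartz estimate gives $\|\bA\Omega v\|_{L^4(I_T\times\RR^2)}\lessapprox\epsilon_0$. Using \eqref{eq:rot} again,
\[
\int_{I_T}\|\bL\Omega^2v\|_{\Hm}dt\lesssim\int_{I_T}\|\bA\Omega v\|_4^2\,dt\lessapprox\epsilon_0^2T^{1/2}.
\]
The integral over $I_0$ is $\lesssim\epsilon_0^2$ by Sobolev embedding, and $\|\Omega^2v(0)\|_{\Hm}\lesssim\epsilon_0$ by \eqref{data}. The claim follows from Lemma \ref{lem:lin} and \eqref{eq:gronwall}.
\end{proof}

\section{Decay estimates}\label{sec:decay}

\subsection{Increments of the profile}

\begin{proposition}\label{prop:incr}
Assume \eqref{boot}. On each $I_T$ there is a function $B$ such that
\[
\|B\|_2\lessapprox\epsilon_0^2T^{-2/3},\qquad\|B\|_\infty\lessapprox\epsilon_0^2T^{-7/6},\qquad\|(\partial_t+iH)(v-B)\|_2\lessapprox\epsilon_0^2T^{-5/3}.
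\]
In particular, $\|f(t)-f(T)\|_2\lessapprox\epsilon_0^2T^{-2/3}$ for $t\in I_T$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of pairs $\lambda\le\mu$ with $\lambda\ge T^{-1}$ and $T^{-1/3}\le\mu\le T^\delta$. It has $\lessapprox1$ elements. Define
\[
B=-i\sum_\Sigma T_{m_1},
\]
where the sum also runs over the signs. By \eqref{eq:nf} and Lemma \ref{lem:division},
\[
(\partial_t+iH)(v-B)=\cN_3+\sum_{\Sigma^c}T_m+\sum_\Sigma\big(T_{m_2\,\xi_1\wedge\xi_2}+iT^\sharp_{m_1}\big).
\]
The term $\cN_3$ is covered by \eqref{eq:N}. Outside $\Sigma$ we use
\[
\|T_m\|_2\lesssim\mu\jb\mu^2\|v_\lambda\|_2\|v_\mu\|_\infty
\]
together with \eqref{eq:L2}--\eqref{eq:Linf}. The pairs with $\mu<T^{-1/3}$ contribute $\lessapprox\epsilon_0^2T^{-5/3}$. Those with $\lambda<T^{-1}$ or $\mu>T^\delta$ contribute $\lessapprox\epsilon_0^2T^{-2}$.

For a pair in $\Sigma$, we have $\jb\mu\lessapprox1$ and $\|v_\lambda\|_2\lessapprox\epsilon_0\lambda$. Lemma \ref{lem:bilinear}, Proposition \ref{prop:weight} and \eqref{eq:L2}--\eqref{eq:N} give
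\begin{align*}
\|T_{m_2\,\xi_1\wedge\xi_2}\|_2&\lessapprox\frac1{T\lambda\mu^2}\cdot\frac{\epsilon_0^2\lambda\mu}T=\frac{\epsilon_0^2}{\mu T^2},\\
\|T^\sharp_{m_1}\|_2&\lessapprox\frac1{\lambda\mu}\big(\|P_\lambda\cN\|_2\|v_\mu\|_\infty+\|v_\lambda\|_2\|P_\mu\cN\|_\infty\big)\lessapprox\frac{\epsilon_0^2}{\mu T^2},\\
\|T_{m_1}\|_2&\lessapprox\frac1{\lambda\mu}\|v_\lambda\|_2\|v_\mu\|_\infty\lessapprox\frac{\epsilon_0^2}{\mu T}.
\end{align*}
Moreover, $\|v_\lambda\|_\infty\lessapprox\epsilon_0\min(\lambda^2,T^{-1})\le\epsilon_0\lambda T^{-1/2}$, so that
\[
\|T_{m_1}\|_\infty\lessapprox\|T_{m_1}\|_r\lessapprox\frac1{\lambda\mu}\|v_\lambda\|_\infty\|v_\mu\|_r\lessapprox\frac{\epsilon_0^2}{\mu T^{3/2}}.
\]
Since $\mu\ge T^{-1/3}$, the proposition follows.
\end{proof}

Put $f^1=f(1)$ and $f^S=f(S)-f(S/2)$ for $S\ge2$, so that $f(T)=\sum_{S\le T}f^S$. Let $h$ be either $P_\lambda f^S$, or $P_\lambda(f(t)-f(S))$ with $t\in I_S$. Propositions \ref{prop:weight}, \ref{prop:Omega2}, \ref{prop:incr} and \eqref{eq:L2} show that
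\begin{equation}\label{eq:h}
\begin{gathered}
\|h\|_2\lesssim\epsilon_0S^{C\delta}\min\big(S^{-2/3},\lambda^{1-2\delta},\jb\lambda^{-N}\big),\\
\|xh\|_2\lesssim\epsilon_0S^{C\delta}(1+\lambda^{-2\delta}),\qquad\|\Omega^2h\|_2\lesssim\epsilon_0\lambda S^{1/2+C\delta}.
\end{gathered}
\end{equation}
We now interpolate these bounds separately for each $S$, as in \cite{You}. Times $t\le1$ need no discussion, since $\|v\|_{X_4}+\|v\|_{X_6}+\|v\|_Y\lesssim\|v\|_{H^N}$.

\subsection{Decay in $L^4$ and $L^6$}

\begin{proposition}\label{prop:Lp}
Assume \eqref{boot}. For $p\in\{4,6\}$ and $t\in I_T$, we have $\|v(t)\|_{X_p}\lesssim\epsilon_0t^{-1+2/p}$.
\end{proposition}

\begin{proof}
By \eqref{eq:h}, $\|h\|_2\lesssim\epsilon_0S^{-1/3+C\delta}\min(\lambda^{1/3},\jb\lambda^{-N/2})$. Since $2/p\ge1/3$, estimate \eqref{eq:disp} gives
\[
\|e^{-itH}h\|_p\lesssim\epsilon_0t^{-1+2/p}S^{-1/9+C\delta}\min\big(\lambda^{1/10},\jb\lambda^{-N/6}\big).
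\]
After multiplication by $\jb\lambda^8$, this is summable in $S$ and $\lambda$.
\end{proof}

\subsection{Decay in $L^\infty$}

\begin{proposition}\label{prop:sharp}
Assume \eqref{boot}. Then $\int_{I_T}\|v\|_Y\,dt\lesssim\epsilon_0$ for every $T$.
\end{proposition}

\begin{proof}
By \eqref{eq:high} and \eqref{eq:Linf}, the frequencies $\lambda<T^{-1}$ and $\lambda>T^\delta$ contribute $\lessapprox\epsilon_0T^{-1/2}$. We may thus assume $T^{-1}\le\lambda\le T^\delta$. Over this range, $\sum_\lambda\lambda^{1/2}\jb\lambda^8\lessapprox1$.

With $B$ as in Proposition \ref{prop:incr},
\[
v(t)-e^{-itH}f(T)=B(t)-e^{-i(t-T)H}B(T)+\int_T^te^{-i(t-s)H}(\partial_s+iH)(v-B)\,ds .
\]
We use the $L^\infty$ bound for $B(t)$, and \eqref{eq:str} for the other two terms. This gives
\[
\int_{I_T}\big\|P_\lambda\big(v-e^{-itH}f(T)\big)\big\|_\infty dt\lessapprox\epsilon_0^2T^{-1/6}.
\]

It remains to treat $e^{-itH}h$ for $h=P_\lambda f^S$ and $S\le T$. Split $h=h'+h''$ by Lemma \ref{lem:split}. By \eqref{eq:h},
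\[
\|h''\|_2\lessapprox\epsilon_0\big(T^{-1}+\min(S^{-2/3},S^{1/2}T^{-1})\big)\lesssim\epsilon_0T^{-4/7},
\]
where we took the geometric mean with weights $3/7$ and $4/7$. By \eqref{eq:str}, all the terms $h''$ together contribute $\lessapprox\epsilon_0T^{-1/14}$.

For $h'$, the parameters of Lemma \ref{lem:split} satisfy
\begin{gather*}
\alpha\lesssim\epsilon_0\lambda^{-1}S^{-7/12+C\delta}\jb\lambda^{-N/8},\\
\beta\lesssim\epsilon_0S^{C\delta}(1+\lambda^{-2\delta}),\qquad\gamma\lesssim\epsilon_0S^{1/2+C\delta}(1+\lambda^{-2\delta}).
\end{gather*}
Therefore
\[
\lambda^{1/2}\jb\lambda^8\int_{I_T}\|e^{-itH}h'\|_\infty dt\lesssim\epsilon_0S^{-1/48+C\delta}\lambda^{1/4}(1+\lambda^{-2\delta})\jb\lambda^{8-N/32}.
\]
For small $\delta$ this is summable in $S$ and $\lambda$, uniformly in $T$. All the other contributions carry a negative power of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
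Propositions \ref{prop:Lp} and \ref{prop:sharp} establish \eqref{improved}. Thus the solution is global, and all the preceding estimates hold for every $t\ge0$.

Interpolating Proposition \ref{prop:incr} with Proposition \ref{prop:energy}, and using $10/N\le\delta$, we find
\[
\|f(t)-f(T)\|_{H^{10}}\lessapprox\epsilon_0T^{-2/3},\qquad t\in[T,2T].
\]
Hence $f$ has a limit $f_\infty\in H^{10}$, and
\[
\|v(t)-e^{-itH}f_\infty\|_{H^{10}}\lesssim\epsilon_0\jb t^{-2/3+C\delta}.
\]
This is the scattering statement, with $n_\infty+iU\phi_\infty=e^{-itH}f_\infty$. It also gives the stated bound for $p=2$. The case $p=6$ is contained in \eqref{improved}, and the intermediate cases follow by interpolation. The case $p=\infty$ is \eqref{eq:Linf}. It remains to choose $\delta$ so that $C\delta\le\kappa$.
\end{proof}

\section{Proof of Theorem \ref{thm:GP}}\label{sec:GP}
For small $\epsilon$, the functions $\rho_0=|\psi_0|^2$ and $\phi_0=2\arg\psi_0$ satisfy the hypotheses of Theorem \ref{thm:main} with $\epsilon_0\lesssim\epsilon$. Solve \eqref{EK} with $K=1/\rho$ and $g=2(\rho-1)$. Then $\sqrt\rho\,e^{i\phi/2}$ is a nonvanishing solution of \eqref{GP}, and it equals $\psi$ by uniqueness in $1+C_tH^2$. All assertions follow from Theorem \ref{thm:main}, except the bound on $\psi-1$. For this we must estimate $\phi$ itself.

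In the normalized variables, $\|\phi\|_\infty\lesssim\sum_\lambda\lambda^{-1}\jb\lambda\|v_\lambda\|_\infty$. Let $t\in[T,2T]$. By \eqref{eq:Linf}, the frequencies $\lambda\ge T^{-1/3}$ contribute $\lessapprox\epsilon T^{-2/3}$.

For $\lambda<T^{-1/3}$, the kernel of $e^{-itH}P_\lambda$ has $L^2$ norm $\lesssim\lambda$. By Lemma \ref{lem:kernel}, its $L^\infty$ norm is $\lesssim\lambda^{3/2}T^{-1/2}$. Interpolating to $L^r$, we get
\[
\|v_\lambda\|_\infty\lesssim(\lambda^{3/2}T^{-1/2})^{1-2\delta}\lambda^{2\delta}\|f\|_{r'}\lessapprox\epsilon\lambda^{3/2-\delta}T^{-1/2}.
\]
These frequencies therefore also contribute $\lessapprox\epsilon T^{-2/3}$. Since $|\psi-1|\lesssim|n|+|\phi|$, the proof is complete. \qed

\end{document}
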